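# On superdiffusion in planar random flows and on the randomly oriented Manhattan lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a particle in a planar incompressible random flow whose stream function fluctuates like $R^\gamma$ over a distance $R$. For $0<\gamma\le 1/2$, we prove that its displacement at time $t$ is $t^{1/(2-\gamma)+o(1)}$, almost surely and in every $L^p$. No parameter is assumed small. The result covers Gaussian flows with a power law spectrum. It also covers the random walk on the randomly oriented Manhattan lattice, which is therefore transient and has the conjectured mean square displacement $t^{4/3+o(1)}$. For Gaussian flows with $\gamma>2/3$, we show that the almost sure law is false.

**Résumé.** Nous considérons une particule dans un écoulement aléatoire incompressible du plan, dont la fonction de courant a un exposant de Hurst $\gamma\in\,]0,1/2]$. Nous montrons que son déplacement au temps $t$ est $t^{1/(2-\gamma)+o(1)}$. Ceci établit l'exposant conjecturé pour le réseau de Manhattan à orientations aléatoires. La loi presque sûre est fausse pour les champs gaussiens avec $\gamma>2/3$.

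## 1. Introduction

Our subject is the behavior, as $t\to\infty$, of the planar diffusion

$$dZ_t=\nabla^\perp\psi(Z_t)\,dt+\sqrt2\,dB_t,\qquad \nabla^\perp=(-\partial_y,\partial_x),\tag{1}$$

and of its lattice version. The stream function $\psi$ is random. The generator is $\mathrm{div}((a+H)\nabla)$, where $a=\mathrm{Id}$ and $H$ is the antisymmetric matrix with entries $\pm\psi$.

Rhodes [19] homogenizes such operators for time dependent and degenerate $a$, under a control of the form $|H|\le Ca$. The limit is Brownian, so crossing a distance $R$ takes a time $R^2$. When $a$ is elliptic, it is enough that $H$ be stationary and square integrable [13, 17]. We ask what replaces this scaling when the control fails because $\psi$ oscillates by $R^\gamma$ on scale $R$, with $0<\gamma<1$. Renormalization heuristics [6] predict a crossing time $R^{2-\gamma}$, that is,

$$|Z_t|\approx t^{1/(2-\gamma)}.\tag{2}$$

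The best known example is the randomly oriented Manhattan lattice. Each row and each column of $\mathbb Z^2$ is a one-way street whose direction is set by a fair coin, and the walker chooses uniformly between the two permitted steps. Here $\gamma=1/2$, and (2) is the conjecture of Redner [18] and of Bouchaud, Georges, Koplik, Provata and Redner [7].

Let us review what is known. A single shear flow can be solved explicitly [5]. Otherwise, resolvent methods give exponents that do not match: see [12] for Gaussian flows. For the Manhattan lattice, Ledger, Tóth and Valkó [14] place the mean square displacement between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace transforms. To our knowledge, even transience was open. The borderline case $\gamma=0$, where the corrections are logarithmic, is treated in [3, 8, 9], and the three-dimensional Manhattan lattice in [16]. The closest work is that of Armstrong, Bou-Rabee and Kuusi [4]. They prove (2) for the variance, in every dimension $d\geq 2$ and with precise constants, when $\gamma$ is sufficiently small.

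In this paper, we prove (2) in the plane for all $\gamma\le1/2$. As in [4], the central estimate is a Poincaré inequality for solutions, improved by the factor $R^\gamma$. Our proof of it is not perturbative. If a solution dissipates too little energy, its level lines must follow those of $\psi$. But $\psi$ has too few long level lines to carry the variation of the solution.

Several ideas are borrowed. The first step rests on Young's estimate [20]. It is in the spirit of Onsager type theorems [10] and of Züst's work on maps that factor through trees [21]. The counting in the second step adapts the work of Angel, Balka, Máthé and Peres on monotone restrictions of rough functions [1, 2]. That planar flows trap particles is well known to physicists [11], and we use this to disprove the almost sure form of (2) for $\gamma>2/3$.

Section 2 contains the assumptions and the results. Section 3 introduces conjugate functions, and Section 4 proves the Poincaré inequality. Exit times are bounded from above in Section 5 and from below in Section 6. The main theorem follows in Section 7. The examples are checked in Section 8, and Section 9 deals with trapping.

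## 2. Notations, setup and main results

Squares and rectangles are closed and parallel to the axes, and *lines* and *segments* are horizontal or vertical. If $Q$ is a square, $kQ$ is the concentric square $k$ times larger. We put $B(z,R)=z+[-R,R]^2$.

Let $\psi:\mathbb R^2\to\mathbb R$ be a random, locally Lipschitz function. We treat two processes together.

- *The diffusion* (1), with generator $L=\Delta+\nabla^\perp\psi\cdot\nabla$. Here $m$ denotes Lebesgue measure.
- *The walk* on $\mathbb Z^2$, which jumps along each oriented edge $e$ at rate $1+b(e)/2$. Here $b(e)=\psi(e_r)-\psi(e_l)$, where $e_r,e_l$ are the centers of the faces on the right and on the left of $e$. We assume that $|b(e)|\le2$ and that $\psi$ interpolates its values at the face centers. The generator is again called $L$, and $m$ is counting measure.

Functions on a square lattice are always interpolated affinely, after cutting each cell along a diagonal. We write $P_z,E_z$ for the law of the process started at $z$ in a fixed flow. We write $\mathbf P,\mathbf E$ for $P_0,E_0$ averaged over the flow. The exit time from a square $Q$ is $\tau_Q$, and $\tau_R=\tau_{B(0,R)}$.

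**Definition 2.1.** *An event depending on $n$ has overwhelming probability if its complement has probability $O(n^{-N})$ for every $N$. We write $X\prec Y$ if, for every $\varepsilon>0$, with overwhelming probability, $X\le n^\varepsilon Y$ simultaneously for all the objects involved (points, rectangles, levels, functions) whose locations lie in $B(0,n)$.*

Replacing $n$ by a constant multiple changes nothing, and we do so without comment.

A *box* of width $R$ is a rectangle with sides $R$ and $4R$. A *crossing* is a simple arc in the box that joins the two long sides and meets them only at its ends. We picture the long sides as vertical, so that disjoint crossings are ordered from bottom to top. Fix $\gamma\in(0,1/2]$.

**Assumption 2.2 (Size).** *We have $|\nabla\psi|\prec1$, and $\operatorname{osc}_Q\psi\prec R^\gamma$ for squares $Q$ of side $R\ge1$.*

**Assumption 2.3 (Thin level sets).** *For segments $I$ of length $t$, scales $1\le\rho\le t$ and levels $\ell\in\mathbb R$, the set $I\cap\{|\psi-\ell|\le\rho^\gamma\}$ can be covered by $\prec(t/\rho)^{1-\gamma}$ segments of length $\rho$.*

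**Assumption 2.4 (Few parallel streams).** *For boxes of width $R\ge1$ and levels $\ell$, every ordered family of disjoint crossings lying alternately in $\{\psi\le\ell-1\}$ and in $\{\psi\ge\ell+1\}$ has $\prec1$ members.*

No stationarity is required. Assumption 2.4 is the one that excludes a single shear.

**Theorem 2.5.** *Let $0<\gamma\le1/2$. Under Assumptions 2.2, 2.3 and 2.4, the following hold for the diffusion and for the walk.*

1. *$\mathbf P$-almost surely, $\ \log|Z_t|/\log t\to1/(2-\gamma)$. In particular, the process is transient.*
2. *For every $p>0$, $\ \mathbf E|Z_t|^p=t^{p/(2-\gamma)+o(1)}$. The same holds for $E_0|Z_t|^p$ in almost every flow.*
3. *In almost every flow, $E_0\tau_R=R^{2-\gamma+o(1)}$.*

We apply this to two families of flows.

*Manhattan flows.* Let $(\eta_j),(\eta'_i)$ be i.i.d. variables in $[-1,1]$, centered and not identically zero. Put $\psi(x,y)=F(x)+G(y)$, where $F'=2\eta'_i$ on $(i-\frac12,i+\frac12)$ and $G'=-2\eta_j$ on $(j-\frac12,j+\frac12)$. From $(i,j)$, the walk jumps to $(i\pm1,j)$ at rate $1\pm\eta_j$ and to $(i,j\pm1)$ at rate $1\pm\eta'_i$. Fair signs give the randomly oriented Manhattan lattice.

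*Gaussian flows.* Let $0<\gamma<1$. Let $\psi$ be centered Gaussian, with stationary increments and a spectral density $S$ such that, for some positive $c,C,k_0,k_1$,

$$c|k|^{-2-2\gamma}\mathbf 1_{|k|\le k_0}\le S(k)\le C|k|^{-2-2\gamma}\mathbf 1_{|k|\le k_1}.\tag{3}$$

**Theorem 2.6.** *Assumptions 2.2–2.4 hold for Manhattan flows with $\gamma=1/2$, and for Gaussian flows with $0<\gamma\le1/2$. In particular, on the randomly oriented Manhattan lattice,*

$$\mathbf E|Z_t|^2=t^{4/3+o(1)},\qquad |Z_t|=t^{2/3+o(1)}\quad\text{almost surely.}$$

Some restriction on $\gamma$ is necessary.

**Proposition 2.7.** *For the diffusion in a Gaussian flow, there is $C$ such that $\liminf_{t\to\infty}\mathbf P(\sup_{s\le t}|Z_s|\le Ct^{1/(2\gamma)})>0$. Hence statement 1 of Theorem 2.5 fails when $2/3<\gamma<1$.*

**Remark 2.8.** We obtain exponents only, not constants or a scaling limit. The range $1/2<\gamma\le2/3$ is left open.

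## 3. Conjugate functions

For both processes, the adjoint $L^*$ in $L^2(m)$ is the generator associated with $-\psi$, which satisfies the same assumptions. For $v$ vanishing outside a square,

$$-\int vLv\,dm=\int|\nabla v|^2 .\tag{4}$$

Integrals of gradients are always taken with respect to Lebesgue measure.

**Definition 3.1.** *A pair $(u,w)$ of Lipschitz functions is admissible in a square if every connected component of $\{u>a\}$ or of $\{u<a\}$ in that square meets its boundary, for every $a$. Its energy density is*

$$e=|\nabla u|^2+|\nabla w-\psi\nabla u|^2 .$$

Admissibility passes to smaller squares.

**Lemma 3.2.** *Let $Q$ have side at least $10$, and let $Lu=0$ in $4Q$. There is $w$ such that $(u,w)$ is admissible in $3Q$ and $\int_{3Q}e\le C\int_{4Q}|\nabla u|^2$. If instead $Lu=-\delta_z$, the same local construction gives a function $w$ that changes by $\pm1$ when continued once around $z$, along a square of side at least $10$ centered at $z$.*

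**Proof.** The condition on components is the maximum principle. It holds for the walk because the rates of the edges leaving a finite set add up to the number of those edges, so no finite set is closed.

For the diffusion, $\nabla^\perp u+\psi\nabla u$ has curl $Lu$. We let $\nabla w$ be this field, and then $e=2|\nabla u|^2$.

For the walk, put $j(z,z')=u(z')-u(z)+\frac12b(z,z')(u(z)+u(z'))$. This current is antisymmetric and has divergence $Lu$. So there is a function $W$ on the faces whose value on the left of each edge exceeds its value on the right by $j$. Across the edge $(z,z')$, the function $W+u(z)\psi$ changes by $(1+\frac12b(z,z'))(u(z')-u(z))$. Hence, on the unit cell centered at $z$,

$$|\nabla W+u\nabla\psi|\le C\max_{|z'-z|\le2}|u(z')-u(z)|.$$

Take $w=W+\psi u$, so that $\nabla w-\psi\nabla u=\nabla W+u\nabla\psi$. In both cases, the last assertion is Stokes' formula. □

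## 4. The Poincaré inequality

**Proposition 4.1.** *For squares $Q$ of side $R\ge1$ and pairs admissible in $3Q$,*

$$(\operatorname{osc}_Qu)^2\prec R^{-\gamma}\,\mathcal E,\qquad\text{where }\ \mathcal E=\int_{3Q}e .$$

### 4.1. Setup

Let $\mathcal P(\nu)$ be the same statement with $R^{-\nu}$ in place of $R^{-\gamma}$. The statement $\mathcal P(0)$ is Lebesgue's classical lemma. Indeed, $\operatorname{osc}_Qu\le\int_{\partial(kQ)}|\nabla u|$ for almost every $k\in[1,3]$, and it suffices to average over $k$. We shall prove that, for $0\le\nu<\gamma$,

$$\mathcal P(\nu)\ \Longrightarrow\ \mathcal P\big(\nu+\gamma(\gamma-\nu)^2/50\big).\tag{5}$$

The iterates converge to $\gamma$, and $\prec$ absorbs any factor $R^\varepsilon$. So (5) implies the proposition.

The *defect* of a segment with ends $p,q$, taken in this order, is

$$|w(q)-w(p)-\psi(p)(u(q)-u(p))|.$$

For a line $D$, let $Y_s(D)$ be the supremum of the total defect of a family of non-overlapping segments of $D\cap2Q$, each of length at most $s$.

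**Lemma 4.2.** *Assume $\mathcal P(\nu)$, with $\nu\le\gamma$. For $1\le s\le R/10$, the average of $Y_s(D)$ over the lines meeting $2Q$ is $\prec s^{\gamma-\nu/2}\mathcal E^{1/2}$.*

**Proof.** On almost every line, the defect is at most $\int_p^q\sqrt e+|\int_p^q(\psi-\psi(p))\,du|$. Let $o$ be the midpoint. The last integral equals the sum of the analogous integrals over $[p,o]$ and $[o,q]$, plus $(\psi(o)-\psi(p))(u(q)-u(o))$. Bisect in this way until all pieces have length at most $1$.

For dyadic $\rho$, the pieces with length in $(\rho,2\rho]$ do not overlap. Each of them meets a bounded number of squares of the grid of mesh $\rho$, and conversely. By Assumption 2.2,

$$Y_s(D)\prec\int_{D\cap2Q}\sqrt e+\sum_{1\le\rho\le s}\rho^\gamma\sum_{P}\operatorname{osc}_Pu,$$

where $P$ runs over the grid squares of side $\rho$ meeting $D\cap2Q$.

The first term has average at most $C\mathcal E^{1/2}$. Each of the $O(R^2/\rho^2)$ grid squares is met by a fraction $O(\rho/R)$ of the lines. By the Cauchy–Schwarz inequality and $\mathcal P(\nu)$, the inner sum has average at most $C(\sum_{\text{all }P}(\operatorname{osc}_Pu)^2)^{1/2}\prec\rho^{-\nu/2}\mathcal E^{1/2}$. Now sum over $\rho$. □

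We start the proof of (5). Squares with $R\le n^\varepsilon$ are covered by $\mathcal P(\nu)$. So we may assume that $R>n^\varepsilon$ and that $n$ is large, and then the factors hidden in $\prec$ are arbitrarily small powers of $R$. Put

$$K=R^{\gamma(\gamma-\nu)/25},\qquad s=RK^{-8/\gamma},\qquad d=RK^{-2},\qquad\rho_0=R/K,\qquad M=\lceil K^3R/s\rceil .$$

Thus $1\le s\ll d\ll\rho_0\ll R$. Normalize the pair so that $\min_Qu=0$ and $\max_Qu=1$. We must rule out the inequality

$$\mathcal E\le R^\nu K^{(\gamma-\nu)/2},\tag{6}$$

which we assume until the end of the section. Since $R^{\gamma-\nu}=K^{25/\gamma}$, it implies

$$M^2\mathcal E\le R^\gamma/K.\tag{7}$$

### 4.2. The level lines of $u$ follow those of $\psi$

**Lemma 4.3.** *There are a box of width $R/2$ in $2Q$, levels $a_0<\dots<a_M$ with gaps at least $c/M$, and crossings $\Gamma_k\subset\{u=a_k\}$, ordered by $k$, with the following property. For at least $M/2$ indices $k$, called good, there are a number $h_k$ and a crossing $\Lambda_k$ strictly between $\Gamma_k$ and $\Gamma_{k+1}$ such that*

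$$|\psi(z)-h_k|\le\rho_0^\gamma\quad\text{and}\quad\operatorname{dist}(z,\Gamma_k)\le3d\qquad\text{for all }z\in\Lambda_k .$$

**Proof.** We use three standard facts of plane topology.

- A compact subset of a topological quadrilateral that meets every path between two opposite sides contains a continuum joining the other two sides.
- A compact subset of an annulus that meets every curve surrounding the hole contains a continuum joining the two boundary components.
- A continuum of finite length is arcwise connected.

*Step 1: the strips.* By the coarea formula, almost every level set of $u$ has finite length, and $u,w$ are differentiable at almost every point of it. We only use such levels.

For $0<a<1$, both $\{u>a\}$ and $\{u<a\}$ connect $Q$ to $\partial(2Q)$. Therefore so does an arc in $\{u=a\}$. This arc contains a crossing of one of the four boxes of width $R/2$ that cover $2Q\setminus Q$. Among five levels at mutual distance at least $1/7$, two cross the same box. Changing $(u,w)$ into $(1-u,-w)$ if needed, the lower crossing has the smaller level.

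Cut the interval between these two levels into $2M+2$ equal parts. The coarea formula gives $\int da\int_{\{u=a\}}\sqrt e\le\mathcal E$. So we can choose $a_0,\dots,a_M$ in every other part, with $\int_{\{u=a_k\}}\sqrt e\le CM\mathcal E$. Choose the crossings $\Gamma_k\subset\{u=a_k\}$ successively, each above the previous one and below the upper crossing. Let $S_k$ be the part of the box strictly between $\Gamma_k$ and $\Gamma_{k+1}$.

Along $\Gamma_k$ we have $du=0$, so $\operatorname{osc}_{\Gamma_k}w\le CM\mathcal E$. Let $w_k$ be a value of $w$ on $\Gamma_k$, and put

$$h_k=\frac{w_{k+1}-w_k}{a_{k+1}-a_k}.$$

*Step 2: the good indices.* Call a line *$k$-bad* if it contains an open segment, included in $S_k$, which has length at least $s$ or defect at least $R^\gamma/(KM)$. The strips are disjoint. Hence a line $D$ is $k$-bad for at most $2R/s+KMR^{-\gamma}Y_s(D)$ indices $k$.

By Lemma 4.2 and (6), the average of $Y_s(D)$ is $\prec R^\gamma(s/R)^{\gamma/2}K^{1/8}=R^\gamma K^{-4+1/8}$. Also $R/s\le MK^{-3}$. Parametrize lines by their fixed coordinate. The measure of the $k$-bad lines, summed over $k$, is then $\prec MRK^{-3+1/8}$, which is $o(Md)$. So, for at least $M/2$ indices $k$, this measure is at most $d/2$. These are the good indices. We fix one of them.

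*Step 3: the strip is thin.* Let $z\in S_k$. Within distance $d$ of $z$, there is a vertical line that meets the box and is not $k$-bad. Move horizontally to it, then vertically. This path leaves $S_k$ within a length $d+s$. So $z$ is within $2d$ of $\Gamma_k\cup\Gamma_{k+1}$.

The points of $S_k$ that are equidistant from $\Gamma_k$ and $\Gamma_{k+1}$ contain a continuum joining the two long sides of the box. Let $\Lambda_k\subset S_k$ be a crossing within distance $1$ of this continuum. Every point of $\Lambda_k$ is within $3d$ of both $\Gamma_k$ and $\Gamma_{k+1}$.

*Step 4: the value of $\psi$.* Let $z\in\Lambda_k$. Choose $r\in[4d,6d]$ such that no side of $B(z,r)$ lies on a $k$-bad line. The part of $\partial B(z,r)$ inside the box is connected, and it meets $\Gamma_k$ and $\Gamma_{k+1}$. So it contains a path through $S_k$ from a point $q\in\Gamma_k$ to a point $q'\in\Gamma_{k+1}$.

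The straight pieces of this path are shorter than $s$, so there are at most two of them. Let $p$ be the corner, or $p=q$ if there is none. The bound on the defects gives

$$|w(q')-w(q)-\psi(p)(a_{k+1}-a_k)|\le 2R^\gamma/(KM).$$

Hence $|\psi(p)-h_k|\le C(R^\gamma/K+M^2\mathcal E)$, which is at most $CR^\gamma/K$ by (7). Moreover $|\psi(z)-\psi(p)|\prec d^\gamma=R^\gamma K^{-2\gamma}$. Both errors are smaller than $\rho_0^\gamma=R^\gamma K^{-\gamma}$ by a power of $K$. □

### 4.3. There are too few level lines

Choose a vertical line $D$ through the box such that the points of $3Q$ within distance $10\rho_0$ of $D$ carry energy at most $C\mathcal E/K$. For good $k$, let $z_k$ be the lowest point of $\Lambda_k\cap D$. The heights of these points increase with $k$. Cut $D$ into intervals of length $\rho$, and let $N(\rho)$ be the number of intervals containing some $z_k$.

**Lemma 4.4.** *We have $N(\rho_0)\prec K^{1-\gamma}$.*

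**Proof.** Let $\rho_0\le\rho\le R$. Run through the good indices in increasing order. Open a new block whenever $h_k$ differs by more than $10\rho^\gamma$ from the first value in the current block.

Take the first crossings $\Lambda_k$ of two consecutive blocks. By Lemma 4.3, there is $\ell\in\rho^\gamma\mathbb Z$ such that one of them lies in $\{\psi\le\ell-1\}$ and the other in $\{\psi\ge\ell+1\}$. There are $\prec(R/\rho)^\gamma$ possible values of $\ell$, by Assumption 2.2. Each is used $\prec1$ times, by Assumption 2.4. So there are $\prec(R/\rho)^\gamma$ blocks.

Let $\rho\le t\le R$. The points $z_k$ are ordered. Hence the number of pairs (block, interval of length $t$) that share a point is at most the number of blocks plus $N(t)$. By Assumption 2.3, each such pair accounts for $\prec(t/\rho)^{1-\gamma}$ intervals of length $\rho$. Thus

$$N(\rho)\prec\big(N(t)+(R/\rho)^\gamma\big)(t/\rho)^{1-\gamma}.\tag{8}$$

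Suppose that $N(t)\prec(R/t)^\vartheta$ for all $t\in[\rho_0,R]$, where $\vartheta\ge1-\gamma\ge\gamma$. This is trivially true for $\vartheta=1$. Apply (8) with $(R/t)^\vartheta=(R/\rho)^\gamma$. We obtain the same bound with $\vartheta$ replaced by $1-\gamma(1-\gamma)/\vartheta$. The fixed points of this map are $\gamma$ and $1-\gamma$. Since $\gamma\le1/2$, the iterates starting from $1$ decrease to $1-\gamma$. □

**End of the proof of Proposition 4.1.** Center a square $P$ of side $3\rho_0$ at the midpoint of each of the $N(\rho_0)$ occupied intervals. If $z_k$ lies in that interval, then $\Gamma_k$ meets $P$, so $u$ takes the value $a_k$ in $P$. The interval therefore contains at most $1+CM\operatorname{osc}_Pu$ of the points $z_k$.

There are at least $M/2$ such points, and $N(\rho_0)\le CK=o(M)$. Hence $\sum_P\operatorname{osc}_Pu\ge c$. By the Cauchy–Schwarz inequality, Lemma 4.4, $\mathcal P(\nu)$ and (6),

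$$c^2\le N(\rho_0)\sum_P(\operatorname{osc}_Pu)^2\prec K^{1-\gamma}\rho_0^{-\nu}\,\frac{\mathcal E}K=K^{\nu-\gamma}R^{-\nu}\mathcal E\le K^{-(\gamma-\nu)/2}.$$

This is absurd. So (6) is false, and (5) is proved. □

Combining Proposition 4.1 with Lemma 3.2, we obtain the form used below. If $Q$ has side $R\ge10$, and $Lu=0$ or $L^*u=0$ in $4Q$, then

$$\operatorname{osc}_Qu\prec R^{-\gamma/2}\|\nabla u\|_{L^2(4Q)}.\tag{9}$$

## 5. Upper bound on exit times

**Proposition 5.1.** *For squares $Q$ of side $R\ge1$, we have $T(Q):=\sup_zE_z\tau_Q\prec R^{2-\gamma}$.*

**Proof.** By (4), Nash's argument [15] bounds the density of the killed process by $C/t$, whatever $\psi$ is. Hence $T(Q)\le CR^2$. Suppose that $T(Q)\prec R^\zeta$ for some $\zeta>2-\gamma$. We improve this exponent.

Let $10\le\rho\le R$ and $\lambda>0$. Solve $\lambda v-Lv=\mathbf 1_Q$ in $10Q$, with $v=0$ outside. Then $0\le\lambda v\le1$, so $|Lv|\le1$ in $10Q$. By (4), $\|\nabla v\|_2^2\le CR^2/\lambda$. Since $\lambda\int v\,dm\le m(Q)$, we also have $\min_{3Q}\lambda v\le1/4$.

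Let $P$ be a square of side $\rho$ meeting $3Q$. Write $v=v_1+v_2$, where $Lv_1=0$ in $4P$ and $v_2=0$ outside $4P$. Then $|v_2|\le T(4P)\prec\rho^\zeta$, and $\|\nabla v_2\|_2^2\prec\rho^{2+\zeta}$ by (4). Apply (9) to $v_1$. Since $\zeta>2-\gamma$,

$$\operatorname{osc}_Pv\prec\rho^{-\gamma/2}R\lambda^{-1/2}+\rho^\zeta .$$

Any two points of $3Q$ are linked by a chain of $CR/\rho$ such squares. It follows that $\lambda v\le1/2$ on $Q$, with overwhelming probability, if we choose

$$1/\lambda=n^\varepsilon\max(R^4\rho^{-2-\gamma},\,R\rho^{\zeta-1}).$$

Now $\lambda v(z)$ dominates the probability that $\tau_Q$ exceeds an independent exponential time of rate $\lambda$. The Markov property then gives $T(Q)\le2/\lambda$.

Taking $\rho=R^{1-\theta}$, we may replace $\zeta$ by $\max(2-\gamma+(2+\gamma)\theta,\ \zeta-\theta(\zeta-1))$. Choose $\theta=(\zeta-2+\gamma)/5$ and iterate. The exponents converge to $2-\gamma$. □

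## 6. Green function and lower bound on exit times

**Proposition 6.1.** *Let $\sqrt n\le R\le n$. Let $g$ be the occupation density of the process started at $z$ and killed on leaving $B(z,8R)$. Put $\mu(r)=\sup\{g(z');\ |z'-z|_\infty\ge r\}$. Then, for each fixed $c>0$,*

$$\mu(cR)\prec R^{-\gamma}\qquad\text{and}\qquad R^{2-\gamma}\prec E_z\tau_{B(z,8R)}.$$

**Proof.** We have $L^*g=-\delta_z$. By Proposition 5.1, $\int g\,dm=E_z\tau_{B(z,8R)}\prec R^{2-\gamma}$. By the maximum principle, each set $\{g>a\}$ with $a>0$ is connected to $z$.

Testing the equation against $\min(g,\mu(r/2))$ gives, for $r\geq 2$,

$$\int_{B(z,r)^c}|\nabla g|^2\le C\mu(r/2).\tag{10}$$

For the walk, this is justified as follows. Let $\Phi$ be the convex function with $\Phi(0)=0$ and $\Phi'=\min(\cdot,\mu(r/2))$. Since $\sum L^*\Phi(g)=0$, the quantity $\Phi'(g(z))=-\sum\Phi'(g)L^*g$ is the sum, over oriented edges $(p,q)$, of the jump rate times

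$$\Phi(g(q))-\Phi(g(p))-\Phi'(g(p))(g(q)-g(p)).$$

These terms are nonnegative. They equal $\frac12(g(q)-g(p))^2$ when both values are at most $\mu(r/2)$. The two rates on an edge add up to $2$, and (10) follows.

*Upper bound.* Let $r=cR$ with $c\le1$. Cover the annulus $B(z,4r)\setminus B(z,2r)$ by a bounded number of squares of side $r/4$. The infimum of $g$ on this annulus is $\prec R^{-\gamma}$, by the bound on $\int g\,dm$. By (9) and (10),

$$R^\gamma\mu(2r)\prec1+\big(R^\gamma\mu(r/2)\big)^{1/2}.\tag{11}$$

We also have the crude bound $\mu(r)\prec n^4$. For the walk, it follows from $g\le\int g\,dm$. For the diffusion, use the local maximum principle on discs of radius $1/n$, where the rescaled drift is bounded. Iterating (11) $J$ times gives $R^\gamma\mu(cR)\prec n^{5/2^J}$, and $J$ is arbitrary.

*Lower bound.* Let $w$ be the conjugate of $g$, defined with the stream function $-\psi$. Cover the annulus $B(z,4R)\setminus B(z,2R)$ by a bounded number of squares of side $R/4$, and apply Lemma 4.2 with $\nu=\gamma$ in each. With (10), this gives a square contour centered at $z$, cut into a bounded number of segments $[p_i,p_{i+1}]$, whose total defect is $\prec R^{\gamma/2}\mu(R/2)^{1/2}$.

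Around the contour, $w$ changes by $\pm1$ and $g$ does not change. Therefore

$$1\prec R^{\gamma/2}\mu(R/2)^{1/2}+\sum_i|\psi(p_i)-\psi(z)|\,|g(p_{i+1})-g(p_i)|\prec R^{\gamma/2}\mu(R/2)^{1/2},$$

by Assumption 2.2, (9) and (10). So $R^{-\gamma}\prec\mu(R/2)$.

There is a path from $z$ to $\partial B(z,R/2)$ on which $g\ge\mu(R/2)/2$. Let $\rho=Rn^{-\varepsilon}$, with $\varepsilon<1/4$. We can center at least $cR/\rho$ squares $P$ of side $\rho$ on this path, so that the squares $4P$ are disjoint and avoid $B(z,R/8)$. By (10) and the upper bound, one of them satisfies $\int_{4P}|\nabla g|^2\prec R^{-\gamma}\rho/R$. By (9),

$$\operatorname{osc}_Pg\prec R^{-\gamma}(\rho/R)^{(1-\gamma)/2}.$$

Hence $g\ge\mu(R/2)/4$ on $P$, and $n^{-2\varepsilon}R^{2-\gamma}\prec\int g\,dm$. Finally, $\varepsilon$ is arbitrary. □

## 7. Long time behavior

**Proof of Theorem 2.5.** Statement 3 follows from Propositions 5.1 and 6.1 and the Borel–Cantelli lemma.

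*Exit times are concentrated.* The Markov property gives $E_z\tau_Q\le t+P_z(\tau_Q>t)\,T(Q)$. Fix a small $\varepsilon>0$ and put $R=n^{1-\varepsilon}$. By Propositions 5.1 and 6.1, with overwhelming probability,

$$P_z(\tau_{B(z,R)}>n^{2-\gamma-3\varepsilon})\ge n^{-\varepsilon/2}\qquad\text{for all }z\in B(0,n).$$

To leave $B(0,n)$, the process must successively leave at least $n^\varepsilon/2$ such squares. In the other direction, $P_0(\tau_Q>2jT(Q))\le2^{-j}$. Hence, for every $N$,

$$\mathbf P(\tau_n\le n^{2-\gamma-3\varepsilon})+\mathbf P(\tau_n\ge n^{2-\gamma+\varepsilon})=O(n^{-N}).\tag{12}$$

In particular, there is no explosion, and $\tau_n=n^{2-\gamma+o(1)}$ almost surely.

*The process does not come back.* Let $r=n^{1-\varepsilon}$. By Proposition 6.1, the expected time spent in $B(0,2r)$ between $\tau_n$ and $\tau_{2n}$ is $\prec r^2n^{-\gamma}$. If the process hits $B(0,r)$ during this period, it then stays in $B(0,2r)$ for an expected time $\succ r^{2-\gamma}$, by the same proposition. So the probability of such a hit is $\prec(r/n)^\gamma=n^{-\varepsilon\gamma}$.

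This is summable over dyadic $n$. Thus, almost surely, for large dyadic $n$ we have $n^{1-\varepsilon}\le|Z_t|\le3n$ whenever $\tau_n\le t<\tau_{2n}$. This proves statement 1.

*Moments.* Statement 1 gives the lower bounds in statement 2. Summing (12) over $n\ge t^{1/(2-\gamma-3\varepsilon)}$ gives $\mathbf E\sup_{s\le t}|Z_s|^p\le t^{p/(2-\gamma)+o(1)}$. The bound in almost every flow follows from Markov's inequality and the Borel–Cantelli lemma along dyadic times. □

## 8. The examples

We prove Theorem 2.6. We begin with a decomposition of Gaussian flows that is valid for all $0<\gamma<1$.

**Lemma 8.1.** *Fix $J$. Let $\theta_1,\dots,\theta_J$ lie in a bounded subset of $C_c^\infty(\mathbb R^2)$, and let $p_j\in\mathbb R^2$ and $r_j\ge1$. Up to an additive constant, $\psi$ has the law of $\psi^0+\sum_j\xi_j\varphi_j$. Here the $\xi_j$ are i.i.d. centered Gaussian variables with a fixed positive variance, independent of the Gaussian field $\psi^0$. For every $N$,*

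$$\varphi_j=r_j^\gamma\,\theta_j((\cdot-p_j)/r_j)+O(r_j^{-N})\quad\text{in }C^1(\mathbb R^2).$$

**Proof.** Define $\varphi_j$ by multiplying the Fourier transform of the main term by a smooth even cutoff, equal to $1$ near $0$ and supported in $|k|\le k_0$. The error bound follows from the rapid decay of $\hat\theta_j$. By (3) and scaling, $\int|\hat\varphi_j|^2/S\le C$.

So, for every finitely supported signed measure $\sigma$ of total mass zero, the Cauchy–Schwarz inequality gives $(\int\varphi_j\,d\sigma)^2\le C\operatorname{Var}\int\psi\,d\sigma$. For a small $c>0$, the form $\operatorname{Var}\int\psi\,d\sigma-c\sum_j(\int\varphi_j\,d\sigma)^2$ is therefore nonnegative. It defines the increments of $\psi^0$. □

**Assumption 2.2.** For Manhattan flows, this is Hoeffding's inequality. For Gaussian flows, $\nabla\psi$ is a smooth stationary Gaussian field and $\operatorname{Var}(\psi(z)-\psi(z'))\le C|z-z'|^{2\gamma}$. A union bound concludes in both cases.

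**Assumption 2.3.** By Assumption 2.2, it suffices to treat integer $\rho\ge n^\varepsilon$ and segments starting in $(\mathbb Z+\frac12)^2$. There are polynomially many of these. Mark points at spacing $\rho$ along the segment, and put $A=n^\varepsilon\rho^\gamma$. We must bound the largest number $\mathcal N$ of marked points whose values lie in one interval of length $A$.

For marked points $p_0<\dots<p_J$ with gaps $r_1,\dots,r_J$, we claim that

$$\mathbf P\big(|\psi(p_j)-\psi(p_0)|\le A\text{ for all }j\big)\le C_J\prod_jAr_j^{-\gamma}.\tag{13}$$

For Manhattan flows, this follows from independence of the increments and the Berry–Esseen theorem. For Gaussian flows, apply Lemma 8.1 with $\theta_j$ equal to $1$ at the origin and supported in the unit disc. The linear map from $\xi$ to $(\psi(p_j)-\psi(p_0))_j$ is triangular with diagonal $(r_j^\gamma)$, up to errors smaller than any power of $n$. Its determinant is thus at least $\frac12\prod r_j^\gamma$, and (13) follows.

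Summing (13) over the points gives

$$\mathbf E\binom{\mathcal N}{J+1}\le C_J\,n\big(n^\varepsilon(t/\rho)^{1-\gamma}\big)^J.$$

So $\mathcal N>n^{2\varepsilon}(t/\rho)^{1-\gamma}$ with probability at most $C_Jn^{1-\varepsilon J}$, and $J$ is arbitrary.

**Assumption 2.4.** Since $|\nabla\psi|\prec1$, an alternating family has $\prec R$ members. We may therefore assume that $R$ exceeds a small power of $n$.

*Manhattan flows.* Let $I$ be the horizontal side of the box, and take the extrema of $F$ over $I$. A crossing in $\{\psi<\ell\}$ passes through the abscissa where $F$ is maximal, at a height $y$ with $G(y)<\ell-\max F$. The whole horizontal section of the box at height $y$ then lies in $\{\psi<\ell\}$, so it meets no crossing of the other type. Likewise, a crossing in $\{\psi>\ell\}$ gives a height $y'$ with $G(y')>\ell-\min F$.

These heights are ordered like the crossings. Between two consecutive ones, $G$ changes by more than $\operatorname{osc}_IF$. Now $R^{1/2}\prec\operatorname{osc}_IF$. Indeed, each of $n^{2\varepsilon}$ disjoint parts of $I$ has an increment larger than $R^{1/2}n^{-\varepsilon}$ with probability bounded below, independently of the others. By Assumption 2.2, consecutive heights are $\succ R$ apart. So there are $\prec1$ of them.

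*Gaussian flows.* Narrow and lengthen the box slightly, and keep the first crossing contained in each arc. We may then suppose that it is a rectangle $\mathcal R$ with integer corners. Put $f=R^\gamma n^{-\varepsilon}$, which we may assume to be at least $1$.

Let $p$ be a point in the left quarter of $\mathcal R$, and let $h$ be a level. Let $V$ be the component of $\mathcal R\cap\{\psi<h+1\}$ containing $p$. Call $(p,h)$ a *shallow valley* if

- $p$ is joined to the right side of $\mathcal R$ by a path in $\mathcal R\cap\{\psi<h\}$, and
- $\psi>h-f$ on $V$.

We show that this is very unlikely. Take equally spaced abscissas $x_0<\dots<x_J$ spanning the right half of $\mathcal R$. Apply Lemma 8.1 with all $r_j=R$. Choose the $j$-th rescaled bump with values in $[0,1]$, equal to $1$ on $\mathcal R\cap\{x=x_j\}$ and to $0$ for $x\le x_{j-1}$. Additive constants do not affect Assumption 2.4, so we work with $\psi_\xi=\psi^0+\sum\xi_j\varphi_j$, and we condition on $\psi^0$.

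Suppose that $(p,h)$ is a shallow valley for two vectors $\xi,\xi'\in[-R,R]^J$. Suppose also that $|\xi_i-\xi'_i|\le R^{-\gamma}/(2J)$ for $i<j$, and that $\xi'_j\ge\xi_j$. Follow the path in $\{\psi_{\xi'}<h\}$ from $p$ until it first reaches $x=x_j$. Along it, $\psi_\xi<h+1$, so it stays in the set $V$ of $\psi_\xi$. At its end, $\psi_\xi<h+1-(\xi'_j-\xi_j)R^\gamma$. Hence

$$\xi'_j-\xi_j\le(f+1)R^{-\gamma}.$$

Apply this one coordinate after the other. The vectors $\xi\in[-R,R]^J$ for which $(p,h)$ is a shallow valley meet at most $(CJf)^J$ cubes of the grid of mesh $R^{-\gamma}/(2J)$. Their probability is at most $C_J(fR^{-\gamma})^J=C_Jn^{-\varepsilon J}$. Moreover, $\xi\in[-R,R]^J$ with overwhelming probability.

Only polynomially many pairs $(p,h)\in n^{-1}\mathbb Z^2\times\frac14\mathbb Z$ matter, and $J$ is arbitrary. So we may assume, in every rectangle, that none of them is a shallow valley.

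Now take an alternating family at level $\ell$, and choose $h\in\frac14\mathbb Z\cap[\ell-\frac34,\ell-\frac12]$. Each crossing in $\{\psi\le\ell-1\}$ is joined within $\{\psi<h\}$ to a grid point $p$ next to its left end. The corresponding sets $V$ are disjoint, because the crossings in $\{\psi\ge\ell+1\}$ separate them. Each contains a point where $\psi\le h-f$, so each has area $\succ f^{2/\gamma}$ by Assumption 2.2. Their number is thus $\prec R^2f^{-2/\gamma}=n^{2\varepsilon/\gamma}$. As $\varepsilon$ is arbitrary, Theorem 2.6 is proved. □

## 9. Trapping

**Proof of Proposition 2.7.** Let $Q=B(0,R)$. Apply Lemma 8.1 with one bump of scale $R$, equal to $1$ on $\frac12Q$ and vanishing on $\partial Q$. The increments of $\psi^0$ have smaller variances than those of $\psi$. By Dudley's bound and Markov's inequality, there is $C_0$ such that, with probability at least $1/2$,

$$\operatorname{osc}_Q\psi^0\le C_0R^\gamma\qquad\text{and}\qquad\int_Q|\nabla\psi^0|^2\le C_0R^2 .$$

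Require in addition that $\xi_1\in[C_0+2,C_0+3]$. The resulting event has probability bounded below, uniformly in $R$.

On this event, for large $R$, the function $\phi=(\psi-\max_{\partial Q}\psi)_+$ on $Q$ vanishes on $\partial Q$ and satisfies

$$0\le\phi\le CR^\gamma,\qquad\|\phi\|_2^2\ge cR^{2+2\gamma},\qquad\|\nabla\phi\|_2^2\le CR^2,\qquad\nabla^\perp\psi\cdot\nabla\phi=0 .$$

Let $v_t(z)=E_z[\phi(Z_t);\tau_Q>t]$. The last identity gives $\frac d{dt}\int v_t\phi=-\int\nabla v_t\cdot\nabla\phi$. By (4), $\int_0^\infty\|\nabla v_t\|_2^2\,dt\le\frac12\|\phi\|_2^2$. Therefore

$$\|\phi\|_\infty^2\int_QP_z(\tau_Q>t)\,dz\ \ge\ \int v_t\phi\ \ge\ \|\phi\|_2^2-\sqrt t\,\|\phi\|_2\|\nabla\phi\|_2 .$$

For $t=c'R^{2\gamma}$ with $c'$ small, the right-hand side is at least $\frac12\|\phi\|_2^2$. So $\int_QP_z(\tau_Q>t)\,dz\ge cR^2$ on our event. Since $\nabla\psi$ is stationary, averaging over the flow gives $\mathbf P(\tau_{2R}>c'R^{2\gamma})\ge c$. This is the first claim. The second follows because $1/(2\gamma)<1/(2-\gamma)$ exactly when $\gamma>2/3$. □
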